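\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{ques}{Question}
\theoremstyle{definition}
\newtheorem{rema}{Remark}
\newtheorem{defi}[rema]{Definition}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\TT{{\mathbb T}}
\def\La{\Lambda}
\def\cA{{\cal A}} \def\cM{{\cal M}} \def\cO{{\cal O}}
\def\cP{{\cal P}} \def\cU{{\cal U}} \def\cW{{\cal W}}
\newcommand{\id}{\operatorname{id}}

\title{Non-uniform hyperbolicity in Aubry--Mather theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct area-preserving $C^\infty$ twist maps of the annulus, arbitrarily close to an integrable map, having an action-minimizing irrational Aubry--Mather set which has non-zero Lyapunov exponents and is not uniformly hyperbolic. This answers a question of Arnaud. We also show that for a $C^1$ twist map a hyperbolic measure can be supported on a minimal invariant curve, which is known to be impossible in regularity $C^{1+\alpha}$.
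\end{abstract}

\section{Introduction}

Aubry--Mather theory \cite{AL,Ma1} associates to an exact area-preserving twist map and to each irrational number $\omega$ a minimal set $K_\omega$ of action-minimizing orbits with rotation number $\omega$. This set is a curve or a Cantor set, and it carries a unique invariant probability measure $\mu_\omega$.

Two kinds of tangent dynamics over $K_\omega$ are familiar.
\begin{itemize}
\item The Lyapunov exponents may vanish, as on a KAM curve. Arnaud and Berger \cite{AB} proved that, for a $C^{1+\alpha}$ map, they vanish whenever $K_\omega$ is contained in an invariant curve.
\item The set $K_\omega$ may be uniformly hyperbolic. This happens for strongly perturbed standard maps (Goroff \cite{Gf}), and, for a generic map, for an open and dense set of rotation numbers (Le Calvez \cite{LC}).
\end{itemize}
Arnaud \cite{A1} described the shape of $K_\omega$ in terms of its exponents. Her results cover a third possibility, for which no example was available. This leads to the following question (see \cite{A1,A3}).

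\begin{ques}[Arnaud]
Does there exist an irrational Aubry--Mather set whose invariant measure has non-zero Lyapunov exponents, and which is not uniformly hyperbolic?
\end{ques}

For linear cocycles over a rotation, this behavior has been known since Herman \cite{H2}. The difficulty for a smooth twist map is that the cocycle cannot be chosen freely: the same function determines both the invariant set and the derivative along it. To our knowledge the question has remained open.

We give a positive answer among the maps of $\TT\times\RR$, $\TT=\RR/\ZZ$, of the form
$$f_V(x,y)=\big(x+y+V'(x),\;y+V'(x)\big),$$
where the \emph{potential} $V$ is a function on $\TT$.

\begin{theo}\label{t.main}
There exist a potential $V\in C^\infty(\TT)$ and an irrational number $\omega$ such that, for the map $f_V$, the measure $\mu_\omega$ has a positive Lyapunov exponent and its support $K_\omega$ is not uniformly hyperbolic.

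One can require that $V$ be arbitrarily $C^\infty$-close to $0$, or instead that the exponent be arbitrarily large.
\end{theo}

The method comes from the work of Bonatti, Crovisier and Shinohara \cite{BCS} on Pesin theory in the $C^1$ topology. They use a property of periodic orbits which is \emph{viral}, in the sense of \cite{BD,Bo}: an arbitrarily small perturbation reproduces it on a longer orbit. They carry a bound on the exponents through the successive generations. The limit is uniquely ergodic, and semi-continuity forces its measure to be hyperbolic.

Their perturbations are small only in the $C^1$ topology, and they do not respect minimality of the action. Our contribution is a viral property of minimizing orbits which is reproduced by $C^\infty$-small changes of the potential. It consists of a transverse homoclinic orbit together with an arc of homoclinic tangencies, all of them minimizing. The next periodic orbit follows the transverse orbit, and so keeps the exponent. The arc provides the next transverse orbit, with a very small angle, and also the next arc. The variational tools are the classical ones of \cite{Ba,Ma2}, and the support of the limit measure is controlled as in \cite{GIKN}.

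\begin{rema}
By \cite{AB}, the set $K_\omega$ in Theorem~\ref{t.main} is a Cantor set which lies on no invariant curve. By \cite{AMB}, the corresponding ground state of the Frenkel--Kontorova model has no phonon gap, although its exponent is positive. Our construction uses very fast rational approximations of $\omega$, and bump functions. It says nothing about Diophantine rotation numbers or analytic potentials.
\end{rema}

The proof in \cite{AB} relies on Pesin theory, so one may ask, in view of \cite{BCS}, whether its regularity assumption is needed. Irrational invariant curves of $C^1$ twist maps which are not differentiable were built by Arnaud \cite{A2} and, with minimal dynamics, by Avila and Fayad \cite{AF}. A short independent argument gives curves with positive exponent.

\begin{theo}\label{t.curve}
For every $\chi>0$ there exists $V\in C^2(\TT)$ such that the $C^1$ twist map $f_V$ has an invariant graph on which it is conjugate to an irrational rotation, and whose invariant measure has Lyapunov exponent at least $\chi$.
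\end{theo}

Sections~\ref{s.limit} to~\ref{s.start} prove Theorem~\ref{t.main}. Section~\ref{s.curve} proves Theorem~\ref{t.curve}.

\section{Hyperbolic measures with non-hyperbolic support}\label{s.limit}

We first recall the variational setting. A \emph{configuration} is a sequence $x\in\RR^\ZZ$. Its \emph{translates} are the sequences $(x_{j+k}+m)_j$, with $k,m\in\ZZ$. Configurations are compared termwise, and $\vee$, $\wedge$ denote the termwise maximum and minimum. We set
$$L_V(s,t)=\tfrac12(t-s)^2+V(s),\qquad
\Delta_V(x,b)=\sum_{j\in\ZZ}\big(L_V(x_j,x_{j+1})-L_V(b_j,b_{j+1})\big),$$
whenever the sum converges absolutely. We call $x$ a \emph{finite variation} of $b$ if they differ at finitely many indices. A configuration $b$ is a \emph{minimizer} if $\Delta_V(x,b)\geq0$ for all its finite variations $x$. It then satisfies
\begin{equation}\label{e.EL}\tag{E}
b_{j+1}-2b_j+b_{j-1}=V'(b_j),
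\end{equation}
which means that the points $(b_j,b_j-b_{j-1})$ project to an orbit of $f_V$.

We use the following classical facts (see \cite{Ba}). Fractions are in lowest terms.
\begin{itemize}
\item[(M1)] Every minimizer $b$ has a rotation number $\rho$, with $|b_j-b_0-j\rho|\leq1$ for all $j$. If $\rho>p/q$, then $b_{j+q}>b_j+p$ for all $j$. Two distinct minimizers with $b\leq c$ satisfy $b_j<c_j$ for all $j$. If $V_k\to V$ in $C^2$, a pointwise limit of minimizers of $V_k$ is a minimizer of $V$, and the rotation numbers converge.
\item[(M2)] For irrational $\omega$, the orbits of the minimizers with rotation number $\omega$ carry a unique invariant probability measure $\mu_\omega$. Its support is $K_\omega$.
\item[(M3)] For each $p/q$ there are \emph{periodic} minimizers, that is, minimizers with $b_{j+q}=b_j+p$. They are exactly the sequences of this type with least action per period. The set $\cM_V(p/q+)$ of the minimizers with rotation number $p/q$ and such that $b_{j+q}\geq b_j+p$ for all $j$ is totally ordered. If $o^-<o^+$ are consecutive periodic minimizers, some element of $\cM_V(p/q+)$ is asymptotic to $o^-$ at $-\infty$ and to $o^+$ at $+\infty$.
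\end{itemize}

The largest Lyapunov exponent of an ergodic measure $\mu$ of $f$ is
\begin{equation}\label{e.L}\tag{L}
\lambda(\mu)=\inf_{N\geq1}\frac1N\int\log\|Df^N\|\,d\mu.
\end{equation}
The other exponent is $-\lambda(\mu)$, since the area is preserved. For a periodic orbit $\cO$, we write $\mu_\cO$ for its invariant probability measure and $\lambda(\cO)=\lambda(\mu_\cO)$.

Here is what the construction produces.

\begin{theo}\label{t.technical}
There are potentials $U_\delta\in C^\infty(\TT)$, $\delta>0$, tending to $0$ as $\delta\to0$, with the following property. For any $0<\chi<\delta$ and any $C^\infty$-neighborhood $\cU$ of $U_\delta$, there exist smooth potentials $V_n$, compact hyperbolic sets $\La_n$ of $f_{V_n}$ and periodic orbits $\cO_n\subset\La_n$ such that:
\begin{itemize}
\item[(\ref{t.technical}-1)] $V_n$ converges in the $C^\infty$ topology to some $V\in\cU$.
\item[(\ref{t.technical}-2)] $\cO_n$ is the orbit of a minimizer of $V_n$, and its rotation number converges to an irrational number $\omega$.
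\item[(\ref{t.technical}-3)] $\lambda(\cO_n)>\chi$.
\item[(\ref{t.technical}-4)] For $n\geq1$, the stable and unstable directions make an angle smaller than $2^{-n}$ at some point of $\La_n$.
\item[(\ref{t.technical}-5)] For each $n$ there is $c_n>0$ such that $\mu_{\cO_m}(B(z,2^{-n}))\geq c_n$ for all $z\in\La_n$ and all $m>n$.
\end{itemize}
\end{theo}

Theorem~\ref{t.main} is obtained by taking $\delta$ small or large and applying the next statement.

\begin{prop}\label{p.limit}
Under the conclusions of Theorem~\ref{t.technical}, the measure $\mu_\omega$ of $f_V$ satisfies $\lambda(\mu_\omega)\geq\chi$, and $K_\omega$ is not uniformly hyperbolic.
\end{prop}

\begin{proof}
By (M1), the orbits $\cO_n$ stay in a compact set, and they accumulate only on orbits of minimizers of $V$ with rotation number $\omega$. Any weak limit of the $\mu_{\cO_n}$ is $f_V$-invariant, so (M2) gives $\mu_{\cO_n}\to\mu_\omega$.

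Fix $N$. By \eqref{e.L} and (\ref{t.technical}-3), we have $\frac1N\int\log\|Df_{V_n}^N\|\,d\mu_{\cO_n}>\chi$. Letting $n\to\infty$ and then taking the infimum over $N$ gives $\lambda(\mu_\omega)\geq\chi$. This is the semi-continuity argument of \cite{BCS}.

By (\ref{t.technical}-5), the closed ball of radius $2^{-n}$ about any point of $\La_n$ has positive $\mu_\omega$-measure. Hence $\La_n$ lies within distance $2^{-n}$ of $K_\omega$. Suppose that $K_\omega$ is uniformly hyperbolic. Then, for the maps $C^1$-close to $f_V$, all the invariant sets in a small neighborhood of $K_\omega$ are hyperbolic, with a uniform lower bound on the angle of the splitting. This contradicts (\ref{t.technical}-4) for large $n$.
\end{proof}

\section{A property $\cP$ on minimizing orbits}\label{s.P}

Let $o$ be a periodic minimizer of $V$ with rotation number $p/q$. Let $a\in\cM_V(p/q+)$ be asymptotic to $o$ at $-\infty$, and to the smallest translate of $o$ above $o$ at $+\infty$. The set $\cA$ of all the translates of $o$ and $a$ is called a \emph{chain} for $V$. It is closed and totally ordered. It defines a compact invariant set $\La(\cA)$, made of a periodic orbit $\cO(\cA)$ and one orbit homoclinic to it.

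The set $Z(\cA)=\{b_0:\ b\in\cA\}\subset\RR$ is closed and countable. Each component of its complement, called a \emph{gap}, has the form $(a^-_0,a^+_0)$, where $a^-<a^+$ are consecutive in $\cA$. Here $a^-$ is a translate of $a$ and $a^+_j=a^-_{j+q}-p$. The group of translations acts freely and transitively on these pairs. So the gaps are the pairwise disjoint intervals $(a^-_j+m,\,a^+_j+m)$, with $j,m\in\ZZ$, and
\begin{equation}\label{e.sum}\tag{G}
\sum_{j\in\ZZ}(a_j^+-a_j^-)=1.
\end{equation}
The \emph{strip} of the gap $(a^-_0,a^+_0)$ is $S=\{x:\ a^-\leq x\leq a^+\}$. By \eqref{e.sum}, the \emph{excess} $e(x)=\Delta_V(x,a^-)$ is well defined on $S$, and it is continuous for the product topology. The \emph{Peierls barrier} on the gap is
$$B(t)=\min\{e(x):\ x\in S,\ x_0=t\}.$$

\begin{lemm}\label{l.barrier}
The following properties hold.
\begin{itemize}
\item[(a)] We have $e\geq0$ on $S$. An element $x\in S$ is a minimizer if and only if $e(x)=0$.
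\item[(b)] A configuration realizing $B(t)$ is minimizing among the finite variations which fix its term of index $0$. In particular it satisfies \eqref{e.EL} for $j\neq0$.
\item[(c)] Suppose that, for $t$ in an interval, $B(t)$ is realized by a configuration $x^t$ such that $u(t)=x^t_{-1}$ and $s(t)=x^t_1$ are continuous. Then, on this interval,
$$B'(t)=2t-u(t)-s(t)+V'(t).$$
\item[(d)] Let $\varphi\in C^\infty(\TT)$ be supported in the projection of the gap, with $\varphi\leq B$ on the gap. Then $\cA$ is also a chain for $V-\varphi$, and the new excess on $S$ is $e(x)-\varphi(x_0)$.
\end{itemize}
\end{lemm}

\begin{proof}
We use the inequality
\begin{equation}\label{e.sub}\tag{S}
L_V(s\vee s',t\vee t')+L_V(s\wedge s',t\wedge t')\leq L_V(s,t)+L_V(s',t').
\end{equation}
Let $y$ be a finite variation of an element of $S$, and let $y^S=(y\vee a^-)\wedge a^+\in S$. Since $a^-$ and $a^+$ are minimizers, \eqref{e.sub} gives
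\begin{equation}\label{e.clamp}\tag{C}
e(y^S)\leq\Delta_V(y,a^-).
\end{equation}

(a) Let $b,x\in S$, with $b$ a minimizer. Replace $b_j$ by $x_j$ for $|j|\leq n$ and let $n\to\infty$. By \eqref{e.sum} we get $e(x)\geq e(b)$. The choice $b=a^-$ shows that $e\geq0$, and the choice $x=a^-$ shows that $e(b)=0$. The converse follows from \eqref{e.clamp}.

(b) This also follows from \eqref{e.clamp}, since $y_0=t$ implies $y^S_0=t$.

(c) Changing only the term of index $0$ of $x^t$ gives
$$B(t')-B(t)\leq L_V(u(t),t')+L_V(t',s(t))-L_V(u(t),t)-L_V(t,s(t)).$$
Exchange $t$ and $t'$ to get a lower bound, and let $t'\to t$.

(d) Let $x$ be a finite variation of some $b\in\cA$. For any $c\in\cA$, the configurations $b\vee c$ and $b\wedge c$ belong to $\cA$, and \eqref{e.sub} gives
$$\Delta_V(x,b)\geq\Delta_V(x\vee c,\,b\vee c)+\Delta_V(x\wedge c,\,b\wedge c).$$
There are finitely many indices $j$ such that $x_j$ belongs to $(a_0^-,a_0^+)+m_j$ for some $m_j\in\ZZ$. Each of them determines the translate $S_j$ of $S$ by $(-j,m_j)$, and these strips are distinct.

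Apply the inequality above successively to the boundary configurations of the strips $S_j$. This cuts $x$ into finitely many pieces. Each piece is a finite variation of an element of $\cA$, so its contribution is non-negative. The piece contained in $S_j$ is a finite variation of one of the two boundaries of $S_j$, which both have zero excess, and its term of index $j$ is $x_j$. So it contributes at least $B(x_j-m_j)$. Therefore
$$\Delta_V(x,b)\geq\sum_jB(x_j-m_j)\geq\sum_j\varphi(x_j).$$
The function $\varphi$ vanishes on the terms of $b$, so $b$ is a minimizer of $V-\varphi$. Finally, for $x\in S$ only the term $x_0$ can project into the support of $\varphi$, because the gaps are disjoint. This gives the formula for the new excess.
\end{proof}

We can now introduce the property which will reproduce itself.

\begin{defi}
Let $V$ be a smooth potential, $\cA$ a chain for $V$, and $I$ a non-trivial compact interval contained in a gap. The triple $(V,\cA,I)$ \emph{satisfies the property $\cP$} if:
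\begin{itemize}
\item[($\cP$-1)] The set $\La(\cA)$ is hyperbolic. That is, $\cO(\cA)$ is hyperbolic and its homoclinic orbit is transverse.
\item[($\cP$-2)] For each $t\in I$, the strip of the gap contains a minimizer $b^t$ with $b^t_0=t$, and the map $t\mapsto b^t_1$ is $C^\infty$.
\end{itemize}
\end{defi}

The first statement below is proved in Section~\ref{s.start}, and the second in Section~\ref{s.viral}.

\begin{prop}\label{p.start}
There are smooth potentials $U_\delta$, $\delta>0$, tending to $0$ as $\delta\to0$, such that every $C^\infty$-neighborhood of $U_\delta$ contains the potential of a triple $(V,\cA,I)$ which satisfies $\cP$ and $\lambda(\cO(\cA))=\delta$.
\end{prop}

\begin{theo}\label{t.viral}
Let $(V,\cA,I)$ satisfy $\cP$. Let $\cO=\cO(\cA)$ have rotation number $\rho$. Fix $\varepsilon>0$, a $C^\infty$-neighborhood $\cU$ of $V$ and a weak neighborhood $\cW$ of $\mu_\cO$. Then there is a triple $(\tilde V,\tilde\cA,\tilde I)$ satisfying $\cP$, with $\tilde V\in\cU$, such that:
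\begin{itemize}
\item[(\ref{t.viral}-1)] The rotation number of $\tilde\cO=\cO(\tilde\cA)$ belongs to $(\rho,\rho+\varepsilon)$.
\item[(\ref{t.viral}-2)] $\lambda(\tilde\cO)>\lambda(\cO)-\varepsilon$ and $\mu_{\tilde\cO}\in\cW$.
\item[(\ref{t.viral}-3)] Every point of $\La(\cA)$ is at distance less than $\varepsilon$ from $\tilde\cO$.
\item[(\ref{t.viral}-4)] The stable and unstable directions make an angle smaller than $\varepsilon$ at some point of $\La(\tilde\cA)$.
\end{itemize}
\end{theo}

\begin{proof}[Proof of Theorem~\ref{t.technical} from Proposition~\ref{p.start} and Theorem~\ref{t.viral}]
Start from a triple $(V_0,\cA_0,I_0)$ given by Proposition~\ref{p.start}, with $V_0$ in the interior of $\cU$. Apply Theorem~\ref{t.viral} repeatedly to obtain triples $(V_n,\cA_n,I_n)$. Set $\La_n=\La(\cA_n)$ and $\cO_n=\cO(\cA_n)$, and let $p_n/q_n$ be the rotation number of $\cO_n$.

In the step from $n$ to $n+1$, we take $V_{n+1}$ so close to $V_n$ that (\ref{t.technical}-1) will hold, and we take
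$$\varepsilon<\min\Big(\lambda(\cO_n)-\chi,\ \frac{2^{-n-1}}{\max(q_0,\dots,q_n)}\Big).$$
This gives (\ref{t.technical}-3) and (\ref{t.technical}-4). The rotation numbers increase to a limit $\omega$ with $0<q_n\omega-p_n\leq2^{-n}$, so $\omega$ is irrational. This gives (\ref{t.technical}-2).

For $\cW$ we take the set of measures which, for every $i\leq n$, give mass larger than $1/(2q_i)$ to each open ball of radius $2^{-i}$ centered on $\cO_i$. This set is weakly open, and by induction it contains $\mu_{\cO_n}$. By (\ref{t.viral}-3), for each $z\in\La_n$ the ball $B(z,2^{-n})$ contains a ball of radius $2^{-n-1}$ centered on $\cO_{n+1}$. So (\ref{t.technical}-5) holds with $c_n=1/(2q_{n+1})$.
\end{proof}

\section{Virality of the property $\cP$ (Theorem~\ref{t.viral})}\label{s.viral}

The proof has three steps. We first select a long minimizing periodic orbit near $\La(\cA)$. We then show that its Peierls barrier is $C^\infty$-small inside $I$. Finally we subtract this barrier from the potential.

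Write $\La=\La(\cA)$ and $\rho=p/q$. Let $a^-<a^+$ bound the strip $S$ of the gap containing $I$, and fix a non-trivial compact interval $J$ in the interior of $I$.

\medskip\noindent\textbf{Step I. Selection of the periodic orbit.}
Let $\psi\geq0$ be a smooth function on $\TT$ whose zero set is the projection of $Z(\cA)$. For $k\geq1$, the set $\cA$ is still a chain for $V+\psi/k$. We claim that
$$\cM_{V+\psi/k}(\rho+)=\cA.$$
Indeed, by (M3) and (M1), any other element $y$ would lie strictly between two consecutive elements of $\cA$. Its excess for $V+\psi/k$ would be at least $\psi(y_0)/k>0$, contradicting Lemma~\ref{l.barrier}(a).

By (M1), minimizers whose rotation numbers decrease to $\rho$ can accumulate only on $\cM_{V+\psi/k}(\rho+)$. So there is a rational number $\rho_k\in(\rho,\rho+1/k)$ such that the orbits of all the minimizers of $V+\psi/k$ with rotation number $\rho_k$ lie in the open $1/k$-neighborhood of $\La$.

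Choose a periodic one, $o^k$. Add to $V+\psi/k$ a small multiple of a non-negative smooth function which vanishes exactly on the terms of $o^k$, and call the result $W_k$. By (M3) and (M1), the only periodic minimizers of $W_k$ with rotation number $\rho_k$ are the translates of $o^k$. If the multiple is small enough, then $W_k\to V$ in $C^\infty$, and all the minimizers of $W_k$ with rotation number $\rho_k$ still lie in the $1/k$-neighborhood of $\La$. By (M3), $o^k$ belongs to a chain $\cA_k$ for $W_k$. We write $\La^k=\La(\cA_k)$ and $\cO^k=\cO(\cA_k)$.

By ($\cP$-1), for large $k$ the sets $\La^k$ are hyperbolic with uniform constants. Their splittings converge to the splitting of $\La$. Three consequences follow.
\begin{itemize}
\item The only invariant probability measure on $\La$ is $\mu_\cO$, so $\mu_{\cO^k}\to\mu_\cO$.
\item The exponent is the integral of the logarithm of the derivative along the unstable direction, so $\lambda(\cO^k)\to\lambda(\cO)$.
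\item The sets $\cO^k$ and $\La^k$ converge to $\La$ in the Hausdorff topology. Indeed, the only other possible limit of a subsequence of $(\cO^k)$ is $\cO$. In that case $\cO^k$ would be the hyperbolic continuation of $\cO$, which has rotation number $\rho\neq\rho_k$.
\end{itemize}
Thus $\cO^k$ satisfies (\ref{t.viral}-1), (\ref{t.viral}-2) and (\ref{t.viral}-3) for large $k$.

\medskip\noindent\textbf{Step II. The new barrier is smooth and small.}
For large $k$, the interval $I$ lies in a gap of $\cA_k$. Let $a^{k,-}<a^{k,+}$ bound its strip $S_k$, and let $B_k$ be its barrier for $W_k$. Since $\La^k\to\La$, we have $a^{k,\pm}\to a^\pm$ pointwise.

\begin{lemm}\label{l.small}
For large $k$ and each $t\in J$, the value $B_k(t)$ is realized by a unique configuration $x^{k,t}$. The functions $u_k(t)=x^{k,t}_{-1}$ and $s_k(t)=x^{k,t}_1$ are smooth, and $B_k\to0$ in $C^\infty(J)$.
\end{lemm}

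\begin{proof}
For the moment, let $x^{k,t}$ denote any configuration realizing $B_k(t)$.

\smallskip
\emph{Convergence of the configurations.} We claim that, for each $j$, the difference $x^{k,t}_j-b^t_j$ tends to $0$, uniformly in $t\in J$ and in the choice of $x^{k,t}$. Let $t_k\to t$ and let $x$ be a pointwise limit of the $x^{k,t_k}$. Then $x\in S$ and $x_0=t$. By Lemma~\ref{l.barrier}(b), both halves $(x_j)_{j\geq0}$ and $(x_j)_{j\leq0}$ are minimizing for $V$.

The right halves of $x$ and $b^t$ are minimizing, start at the same point and are asymptotic. So the difference of their actions is zero. The configuration equal to $b^t$ for $j\leq0$ and to $x$ for $j\geq0$ therefore has zero excess. It is a minimizer, it satisfies \eqref{e.EL}, and so it coincides with $b^t$. The same argument applies to the left half. Hence $x=b^t$, which proves the claim.

\smallskip
\emph{Smoothness.} We use the stable manifold theorem for hyperbolic sets (see \cite{HPS}), in the following form. There is $r>0$ such that, for large $k$ and $z\in\La^k$, any point whose forward orbit under $f_{W_k}$ stays $r$-close to that of $z$ lies in the interior of the local stable manifold of $z$. The same holds for $f_V$ and $\La$. These local manifolds are compact embedded arcs, and they depend continuously on the point and on the map in the $C^\infty$ topology.

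Choose $N\geq2$ such that $\sum_{|j|<N-1}(a^+_j-a^-_j)>1-r/4$. The same inequality holds for $a^{k,\pm}$ when $k$ is large. By \eqref{e.sum}, applied to $\cA_k$, the total width of $S_k$ over the indices $|j|\geq N-1$ is less than $r/4$. So, from time $N$ on, the orbit defined by $x^{k,t}$ stays $r$-close to the orbit defined by $a^{k,-}$.

It follows that the point $(x^{k,t}_1,\,x^{k,t}_1-t)$ belongs to the arc $\gamma_k$ obtained by pulling back, by $f_{W_k}^{N-1}$, the local stable manifold of the point of $a^{k,-}$ at time $N$. The arcs $\gamma_k$ converge, as $C^\infty$ embeddings, to the corresponding arc $\gamma$ for $f_V$ and $a^-$. For the same reason, $\gamma$ contains the curve
$$t\mapsto(b^t_1,\,b^t_1-t),\qquad t\in I.$$
By ($\cP$-2) this is a smooth subarc of $\gamma$, on which $t=x-y$ is a coordinate.

For large $k$, the part of $\gamma_k$ which is close to this subarc and satisfies $x-y\in J$ is therefore a curve $t\mapsto(s_k(t),s_k(t)-t)$, where $s_k$ converges to $t\mapsto b^t_1$ in $C^\infty(J)$. The claim above shows that $x^{k,t}_1=s_k(t)$.

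Unstable manifolds give in the same way $x^{k,t}_{-1}=u_k(t)$, where $u_k$ converges to $t\mapsto b^t_{-1}$ in $C^\infty(J)$. Note that $b^t_{-1}$ is smooth in $t$ by \eqref{e.EL}. The terms of indices $0$ and $\pm1$ determine $x^{k,t}$, so it is unique.

\smallskip
\emph{Smallness.} By Lemma~\ref{l.barrier}(c), $B_k'=2t-u_k-s_k+W_k'$. This converges in $C^\infty(J)$ to $2t-b^t_{-1}-b^t_1+V'(t)$, which is $0$ by \eqref{e.EL}.

It remains to show that $B_k(t)\to0$ for one value $t\in J$. Let $y^{k,n}$ equal $b^t$ for $|j|\leq n$ and $a^{k,-}$ elsewhere. By \eqref{e.clamp},
$$0\leq B_k(t)\leq\Delta_{W_k}(y^{k,n},a^{k,-}).$$
Let $k\to\infty$ and then $n\to\infty$. The right-hand side tends to the excess of $b^t$ for $V$, which is $0$.
\end{proof}

\noindent\textbf{Step III. A new transverse orbit and a new arc.}
We fix the following objects, which depend only on $J$:
\begin{itemize}
\item a point $t_*$ and a non-trivial compact interval $\tilde I\not\ni t_*$, both in the interior of $J$;
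\item a smooth function $\kappa$ with values in $[0,1]$, supported in the interior of $J$, and equal to $1$ near $\tilde I\cup\{t_*\}$;
\item a smooth function $\zeta\geq0$, equal to $0$ on $\tilde I$ and to $(t-t_*)^2$ near $t_*$.
\end{itemize}

\begin{lemm}\label{l.open}
Let $\cA^\circ$ be a chain for a smooth potential $W$, with hyperbolic periodic orbit. Suppose that $J$ lies in a gap, and that for $t\in J$ the barrier $B(t)$ is realized by a configuration $x^t$ such that $u(t)=x^t_{-1}$ and $s(t)=x^t_1$ are smooth. For $\eta>0$, set
$$\varphi=\kappa\,(B-\eta\zeta),\qquad\tilde V=W-\varphi,$$
where $\varphi$ is regarded as a function on $\TT$. Let $\tilde\cA$ consist of the periodic elements of $\cA^\circ$ and the translates of $x^{t_*}$.

Then $(\tilde V,\tilde\cA,\tilde I)$ satisfies $\cP$. The maps $f_{\tilde V}$ and $f_W$ coincide near the periodic orbit. The angle of the splitting is at most $2\eta$ at some point of $\La(\tilde\cA)$.
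\end{lemm}

\begin{proof}
The function $\varphi$ is smooth by Lemma~\ref{l.barrier}(c), and $\varphi\leq\kappa B\leq B$. By Lemma~\ref{l.barrier}(d), $\cA^\circ$ is a chain for $\tilde V$, and the new excess of $x^t$ is $B(t)-\varphi(t)$. This vanishes for $t\in\tilde I\cup\{t_*\}$, so for these values $x^t$ is a minimizer of $\tilde V$.

Let $p^\circ/q^\circ$ be the rotation number of $\cA^\circ$. The translation by $(q^\circ,-p^\circ)$ sends the lower boundary of the strip to its upper boundary. So these minimizers belong to the totally ordered set $\cM_{\tilde V}(p^\circ/q^\circ+)$. They have the same asymptotics as the boundaries of the strip. Hence $\tilde\cA$ is a chain for $\tilde V$.

The gaps of $\cA^\circ$ are disjoint, so $t_*$ is the only point of $Z(\tilde\cA)$ in $J$. Thus $\tilde I$ lies in a gap of $\tilde\cA$, and by the ordering each $x^t$, $t\in\tilde I$, lies in the strip of this gap. This proves ($\cP$-2).

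The support of $\varphi$ avoids the periodic orbit, and it avoids all the terms $x^t_j$ with $j\neq0$. So the periodic orbit is still hyperbolic, and both halves of $x^t$ still solve \eqref{e.EL} for $\tilde V$. They converge to the periodic orbit uniformly in $t$, by \eqref{e.sum}. Therefore the graphs over $J$ of
$$y^u(t)=t-u(t)\qquad\text{and}\qquad y^s(t)=s(t)-t-\tilde V'(t)$$
are arcs of its unstable and stable manifolds for $f_{\tilde V}$. By Lemma~\ref{l.barrier}(c),
$$y^u-y^s=B'-\varphi',$$
which equals $2\eta(t-t_*)$ near $t_*$. The two graphs cross at the point defined by $x^{t_*}$, with slopes differing by $2\eta$. This proves ($\cP$-1) and the bound on the angle.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t.viral}]
By Lemma~\ref{l.small}, for large $k$ we can apply Lemma~\ref{l.open} to $W=W_k$ and $\cA^\circ=\cA_k$, with $\eta=1/k$. The functions $\kappa$ and $\zeta$ do not depend on $k$, so
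$$\tilde V=W_k-\kappa\,(B_k-\zeta/k)$$
converges to $V$ in $C^\infty$ as $k\to\infty$. The periodic orbit of the new triple is $\cO^k$, with the same exponent as for $W_k$. It satisfies (\ref{t.viral}-1) to (\ref{t.viral}-3) by Step I. Property (\ref{t.viral}-4) holds as soon as $2/k<\varepsilon$.
\end{proof}

\section{Construction of a potential satisfying $\cP$}\label{s.start}

We use an observation of Herman \cite{H1}. Let $g$ be an increasing homeomorphism of $\RR$ commuting with $t\mapsto t+1$. The periodic function $g+g^{-1}-2\id$ has zero mean. If it is $C^1$, we can write
\begin{equation}\label{e.herman}\tag{H}
U'=g+g^{-1}-2\id
\end{equation}
for a potential $U$ with zero mean. The orbits of $g$ then solve \eqref{e.EL} for $U$, so the graph of $\id-g^{-1}$ is invariant under $f_U$.

These orbits are minimizers. Indeed, let $\Sigma$ be a primitive of $\id-g^{-1}$. The function $L_U(s,t)-\Sigma(t)+\Sigma(s)$ has partial derivatives $g^{-1}(t)-s$ in $t$ and $g(s)-t$ in $s$. So it attains its global minimum exactly on the graph $t=g(s)$.

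\begin{proof}[Proof of Proposition~\ref{p.start}]
Let $X$ be a $1$-periodic vector field on $\RR$ which is smooth and positive outside $\ZZ$, and equal to $|t|$ near $0$. Let $g$ be its time-$\delta$ map. On both sides of $0$ we have
$$g(t)+g^{-1}(t)-2t=(e^\delta+e^{-\delta}-2)\,t.$$
So \eqref{e.herman} defines a smooth potential $U_\delta$, which tends to $0$ in $C^\infty$ as $\delta\to0$. The fixed point $(0,0)$ of $f_{U_\delta}$ has eigenvalues $e^{\pm\delta}$.

The constant configuration $0$ and the $g$-orbit of $1/2$ generate a chain for $U_\delta$. For $t$ in the gap $(1/2,g(1/2))$, the $g$-orbit of $t$ is a minimizer in the strip. Hence $B=0$ on this gap, with $u=g^{-1}$ and $s=g$, which are smooth there. Lemma~\ref{l.open}, applied to any non-trivial compact interval $J$ of the gap and to a small $\eta$, gives the required triple.
\end{proof}

This completes the proof of Theorem~\ref{t.main}.

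\section{A hyperbolic invariant curve in class $C^1$}\label{s.curve}

The idea is to prescribe the derivative cocycle first, and to recover the curve from a positive eigenmeasure. For $\beta>1$ and $E\in\RR$, consider the almost Mathieu equation
\begin{equation}\label{e.AM}\tag{A}
\xi_{j+1}+\xi_{j-1}=\big(E+w(\theta+j\omega)\big)\,\xi_j,\qquad w(\theta)=2\beta\cos2\pi\theta.
\end{equation}
We need two known facts.
\begin{itemize}
\item For every irrational $\omega$ and every $E$, the Lyapunov exponent of \eqref{e.AM} is at least $\log\beta$ (Herman \cite{H2}).
\item If $\omega$ is irrational and $|\omega-p_k/q_k|\leq k^{-q_k}$ for a sequence of rational numbers, then \eqref{e.AM} has no non-zero solution in $\ell^2(\ZZ)$, for any $E$ and $\theta$ (Gordon \cite{Go}, Avron and Simon \cite{AS}).
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t.curve}]
Take $\beta=e^\chi$ and $\omega$ as in the second fact, and let $R(\theta)=\theta+\omega$.

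\medskip\noindent\textbf{Step I.}
For a probability measure $\nu$ on $\TT$, the measure $R_*\nu+R^{-1}_*\nu+(2\beta-w)\nu$ is positive and has mass at least $2$. Normalizing it defines a weakly continuous map of the set of probability measures into itself. By the Schauder--Tychonoff theorem this map has a fixed point $\nu$. Thus, for some $E\in\RR$,
$$R_*\nu+R_*^{-1}\nu=(E+w)\,\nu.$$
The support of $\nu$ is invariant under $R$, so it is the whole circle. If $\nu$ had an atom $\theta$, the masses $\xi_j=\nu(\{\theta+j\omega\})$ would form a non-zero summable solution of \eqref{e.AM}. So $\nu$ has no atom.

\medskip\noindent\textbf{Step II.}
Lift $\nu$ to a periodic measure on $\RR$ and set $H(\theta)=\int_0^\theta d\nu$. This is an increasing homeomorphism which commutes with the unit translation. Let $g=H\circ R\circ H^{-1}$. If $x=H(\theta)<x'=H(\theta')$, the increment of $g+g^{-1}$ between $x$ and $x'$ is
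$$\nu([\theta,\theta']+\omega)+\nu([\theta,\theta']-\omega)
=\int_\theta^{\theta'}(E+w)\,d\nu=\int_x^{x'}\big(E+w\circ H^{-1}(t)\big)\,dt.$$
Hence $g+g^{-1}$ is $C^1$. Formula \eqref{e.herman} defines a potential $V\in C^2(\TT)$ such that $2+V''=E+w\circ H^{-1}$. The map $f_V$ preserves the graph of $\id-g^{-1}$, and its restriction to this graph is conjugate to $R$.

\medskip\noindent\textbf{Step III.}
Along the orbit $x_j=H(\theta+j\omega)$, the linearization of \eqref{e.EL} is
$$\xi_{j+1}+\xi_{j-1}=\big(2+V''(x_j)\big)\,\xi_j,$$
which is exactly \eqref{e.AM}. The invariant measure on the graph corresponds to Lebesgue measure in the variable $\theta$. Its Lyapunov exponent is therefore at least $\log\beta=\chi$.
\end{proof}

\end{document}
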